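\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The sharp Weyl law for H\"older continuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider second order elliptic operators in divergence form on a closed manifold of dimension $n\geq2$. We show that Weyl's law holds with the sharp remainder $O(\lambda^{n-1})$ whenever the coefficients are H\"older continuous of order $9/10$. In particular, it holds for every Lipschitz Riemannian metric. For $C^{r}$ coefficients with $r<9/10$ we obtain the remainder $O(\lambda^{n-10r/9})$, and we show that the sharp remainder can fail for $r<1/2$.
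\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $M$ be a closed smooth manifold of dimension $n\geq2$, with a smooth positive density $\ud x$. Let $G$ be a real positive definite quadratic form on $T^{*}M$ and $\rho$ a positive function, both continuous. The form $\int_{M}G(\ud u,\ud\bar u)\ud x$ defines a self-adjoint operator $L=-\rho^{-1}\mathrm{div}(G\nabla)$ on $L^{2}(M,\rho\,\ud x)$. The main example is the Laplace--Beltrami operator of a continuous Riemannian metric. Let $\cN(\lambda)$ be the number of eigenvalues of $L$ in $[0,\lambda^{2}]$, and set
\[
\cW:=(2\pi)^{-n}\,\mathrm{vol}\{(x,\xi)\in T^{*}M\mid G_{x}(\xi,\xi)\leq\rho(x)\}.
\]
A classical problem is to determine, in terms of the regularity of $G$ and $\rho$, for which $\theta$ one has
\begin{equation}\label{eq:weyl}
\cN(\lambda)=\cW\lambda^{n}+O(\lambda^{n-\theta})\quad(\lambda\to\infty).
\end{equation}

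For smooth coefficients \eqref{eq:weyl} holds with $\theta=1$, by work of Avakumovi\'c~\cite{Ava} and H\"ormander~\cite{Hor}, and the sphere shows that this is optimal. Early results for rough coefficients, such as those of M\'etivier~\cite{Met}, give smaller exponents. Zielinski~\cite{Zie} obtained $\theta=1$ for $C^{1,1}$ coefficients, and Ivrii~\cite{Ivr00} did so for $C^{1+\varepsilon}$ coefficients. Bronstein and Ivrii~\cite{BroIvr} then only required the first derivatives to have modulus of continuity $|\log t|^{-1}$. See \cite{Ivr16} for a survey and \cite{Mik} for more recent work. As far as we know, the sharp remainder has remained open for Lipschitz, and even for $C^{1}$, coefficients, and no exponent $\theta>r$ has been obtained for general $C^{r}$ coefficients with $0<r<1$.

There are two reasons why $\theta=r$ looks like a natural limit. First, the usual method encloses $L$ between two operators with regularized coefficients. The regularization takes place at a scale no smaller than the wavelength $\lambda^{-1}$, and so the two Weyl terms differ by an amount of order at least $\lambda^{n-r}$. Second, the corresponding pointwise estimate cannot be improved. The kernel of the spectral projection of $\sqrt{L}$ onto $[\lambda,\lambda+1]$ is $O(\lambda^{n-r})$, by work of Smith~\cite{Smi} in the Lipschitz case and of Koch, Smith and Tataru~\cite{KST07} for $r<1$, and the examples in \cite{KST07} show that this exponent is optimal. See also \cite{KST14,CNS}.

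\subsection{Main results}
We show that the counting function is not subject to this limit.

\begin{theorem}\label{thm:main}
Let $0<r<1$, and suppose that $G$ and $\rho$ are of class $C^{r}$. Then \eqref{eq:weyl} holds with $\theta=\min(1,10r/9)$. In particular, if $r\geq9/10$ then
\[
\cN(\lambda)=\cW\lambda^{n}+O(\lambda^{n-1}).
\]
\end{theorem}

This settles the Lipschitz and $C^{1}$ cases, and it gives an exponent $\theta>r$ for every $r\in(0,1)$. For $r\geq9/10$ it implies that $\cN(\lambda+1)-\cN(\lambda)=O(\lambda^{n-1})$, whereas integration of the optimal pointwise bound gives $O(\lambda^{n-r})$. We will deduce Theorem \ref{thm:main} from a microlocal statement, Theorem \ref{thm:micro}.

Some lower bound on $r$ is needed for the sharp remainder. By Proposition \ref{prop:example}, for $r<1/2$ one cannot take $\theta>2r$ in general. Hence the critical H\"older exponent lies in $[1/2,9/10]$. We do not determine its value, and we do not expect $9/10$ to be optimal.

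\subsection{Overview of the proof}
The number $\cN(\lambda)$ is the trace of the spectral projection $P$ of $H=-\lambda^{-2}\mathrm{div}(G\nabla)-\rho$ onto $(-\infty,0]$. Let $A$ localize to a small set of positions and directions. We replace $H$ by an operator $\wt H$ with regularized coefficients, modified away from these directions so that all waves move forward. The corresponding projection $Q$ for $\wt H$ satisfies a sharp local Weyl law. Here we combine positive commutators, as in \cite{Kat,HSS}, with freezing of coefficients, as in Ivrii's method \cite{Ivr16}; evolutions in a distinguished spatial direction are also used in \cite{Smi,KST14}. Instead of a Tauberian theorem we then use the identity
\begin{equation}\label{eq:index}
\|PA\|_{\HS}^{2}-\|AQ\|_{\HS}^{2}=\|PA(1-Q)\|_{\HS}^{2}-\|(1-P)AQ\|_{\HS}^{2},
\end{equation}
a relative of the index formula for a pair of projections \cite{ASS}. The right side is small if most waves keep their direction. It is quadratic in $A$, and a small number of trapped waves does not affect it much.

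To control the change of direction we adapt the main idea of Rozendaal's work~\cite{Roz} on rough pseudodifferential operators on Hardy spaces for Fourier integral operators. There the symbol is smoothed twice, and the frequencies of the coefficients are grouped dyadically. A piece of frequency $\mu$ turns a wave of frequency $\lambda$ by an angle $O(\mu/\lambda)$. One can therefore estimate that piece in the supremum norm, after which an average over the sphere of directions remains. We follow this scheme in Hilbert--Schmidt norm, with a mean square over directions in place of the maximal function in \cite{Roz}. The small angle gains a factor $\mu/\lambda$ in commutators with $A$. The average gains a further power of $\mu$, because a given oscillation of the coefficients resonates with few directions, as in the averaging lemmas of kinetic theory \cite{GLPS}. This second gain is what takes us below one derivative. For the low frequencies of the coefficients we exploit it by correcting the symbol of $A$, one dyadic scale at a time. For the other frequencies we estimate the interaction of two thin energy shells.

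\subsection{Organization of this article}
Section \ref{sec:prelim} describes the local setting and the operator $\wt H$. The frequencies at which $H$ is elliptic are treated in Section \ref{sec:elliptic}. Section \ref{sec:directions} contains the estimates on the change of direction. These are combined in Section \ref{sec:char}, where Theorem \ref{thm:main} and Proposition \ref{prop:example} are proved.

\subsection{Notation}
We write $B_{s}=\{x\in\Rn\mid|x|<s\}$, $\lb x\rb=(1+|x|^{2})^{1/2}$ and $D=-i\nabla$. The letters $\mu,\nu,m$ denote elements of $\{1,2,4,\ldots\}$, and $N$ is an arbitrarily large integer. A norm without subscript is an $L^{2}$ norm or the associated operator norm, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. For $h>0$, the space $H^{1}_{h}$ has norm $\|u\|+\|h\nabla u\|$, and $H^{-1}_{h}$ is the dual of $H^{1}_{h}(\Rn)$. We set
\[
\Op(e)u(x):=(2\pi)^{-n}\int_{\Rn}e^{ix\cdot k}e(x,hk)\wh u(k)\ud k
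\]
and $\{p,e\}:=\nabla_{\xi}p\cdot\nabla_{x}e-\nabla_{x}p\cdot\nabla_{\xi}e$. A \emph{bump function at scale} $s$ is a function $\phi$ supported in a ball of radius $O(s)$ with $|\partial^{\beta}\phi|\lesssim s^{-|\beta|}$ for all $\beta$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rough coefficients}\label{subsec:coef}
Until the proof of Theorem \ref{thm:main} we work in the following setting. Let $\alpha:=9/10$ and let $h>0$ be small. Let $H$ be the self-adjoint operator on $L^{2}(M,\ud x)$ given by the form
\[
\int_{M}\big(h^{2}G(\ud u,\ud\bar u)-\rho|u|^{2}\big)\ud x,
\]
where $\rho\leq C_{0}$. We fix a chart, identified with $B_{2}$, in which $\ud x$ is Lebesgue measure. There $H=hD\cdot G\,hD-\rho$. We assume that $c:=(G,\rho)$ extends continuously from $B_{2}$ to $\Rn$ in such a way that
\begin{equation}\label{eq:hyp}
|c(x)-(\mathrm{Id},1)|\leq\varepsilon_{0},\qquad|c(x)-c(y)|\leq(|x-y|+h)^{\alpha}\quad(x,y\in\Rn),
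\end{equation}
where $\varepsilon_{0}=\varepsilon_{0}(n)$ is small. Set $p(x,\xi):=G(x)\xi\cdot\xi-\rho(x)$, and fix a real $\chi\in C^{\infty}_{c}(B_{1})$. Implicit constants depend only on $n$, $C_{0}$, and bounds for derivatives of the cutoffs.

Write $P_{I}:=\mathbf{1}_{I}(H)$ and $P:=P_{(-\infty,0]}$, and let $(u_{j})_{j}$ be an orthonormal basis with $Hu_{j}=E_{j}u_{j}$. Clearly
\begin{equation}\label{eq:energy}
\|u\|_{H^{1}_{h}(B_{2})}^{2}\lesssim\lb(H+C_{0}+1)u,u\rb\quad(u\in H^{1}(M)).
\end{equation}
By duality, if $v\in L^{2}$ has compact support in $B_{2}$, then
\begin{equation}\label{eq:dual}
\|P_{[-s,s]}(hD)^{\beta}v\|\lesssim(1+s)^{1/2}\|v\|\quad(s>0,\ |\beta|\leq1).
\end{equation}

Fix a real radial $\varphi\in C^{\infty}_{c}(B_{2})$ equal to $1$ on $B_{1}$. Set $c_{\leq\mu}:=\varphi(D/\mu)c$, $c_{1}:=c_{\leq1}$, and $c_{\mu}:=c_{\leq\mu}-c_{\leq\mu/2}$ for $\mu\geq2$. By \eqref{eq:hyp},
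\begin{equation}\label{eq:LP}
\|c-c_{\leq\mu}\|_{\infty}\lesssim\mu^{-\alpha},\qquad\|\partial^{\beta}c_{\mu}\|_{\infty}\lesssim\mu^{|\beta|-\alpha}\quad(\mu\leq1/h).
\end{equation}
We let $p_{\leq\mu}$ and $p_{\mu}$ be the symbols with these coefficients. Let $\mu_{1}$, $\mu_{2}$ and $\mu_{3}$ be the largest dyadic numbers with
\[
\mu_{1}\leq h^{-2/3},\qquad\mu_{2}\leq h^{-10/11},\qquad\mu_{3}\leq(100h)^{-1}.
\]
Write $c^{\sharp}:=c_{\leq\mu_{2}}$, and define $p^{\sharp}$ and the differential operator $H^{\sharp}$ on $\Rn$ accordingly. Then $\|c^{\sharp}\|_{C^{\alpha}}\lesssim1$ and $|c^{\sharp}-(\mathrm{Id},1)|\lesssim\varepsilon_{0}$. We will freeze coefficients at the length scale $\ell$ and the energy scale $\sigma$ given by
\[
\ell:=h^{10/19},\qquad\sigma:=h^{9/19}=\ell^{\alpha}=h/\ell.
\]

Two elementary facts will be used. If $\Phi\in C^{\alpha}$ is supported in $B_{1}$, then $\|\Phi-\varphi(8D/\mu)\Phi\|_{L^{1}}\lesssim\mu^{-\alpha}\|\Phi\|_{C^{\alpha}}$. Since $2\alpha>1$, this and \eqref{eq:LP} give, uniformly in $z\in\Rn$,
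\begin{equation}\label{eq:pairing}
\Big|\int\Phi(y)\nabla c^{\sharp}(y+z)\ud y\Big|\lesssim\|\Phi\|_{C^{\alpha}},\qquad\Big|\int\Phi\,(c-c^{\sharp})\Big|\lesssim\mu_{2}^{-2\alpha}\|\Phi\|_{C^{\alpha}}.
\end{equation}
Also, if $f\in L^{\infty}(\Rn)$ and $\phi$ is a bump function at scale $s$, then
\begin{equation}\label{eq:tail}
\int_{\mathrm{dist}(k,\,\supp\wh f\,)>\mu/4}|\wh{\phi f}(k)|^{2}\ud k\lesssim(\mu s)^{-2}s^{n}\|f\|_{\infty}^{2}.
\end{equation}
Indeed, in this integral $\phi$ may be replaced by $\phi-\varphi(8D/\mu)\phi$, which has $L^{2}$ norm $O(\mu^{-1}\|\nabla\phi\|)$.

\subsection{One-way operators}\label{subsec:oneway}
Fix $\omega\in S^{n-1}$ and write $U_{s}:=\{\xi\mid|\xi-\omega|<s\}$. After a rotation, $\omega=(1,0,\ldots,0)$, and we write $\xi=(\xi_{1},\xi')$. Choose real smooth functions $\kappa$, $\kappa_{0}$ and $b$ as follows:
\begin{itemize}
\item $\kappa(s)=s^{2}-1$ on $[1/2,3/2]$, $\kappa'\geq1/2$ on $\R$, and $\kappa(s)=s$ for large $|s|$;
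\item $\kappa_{0}\in C^{\infty}_{c}(\R^{n-1})$, and $\kappa_{0}(\xi')=|\xi'|^{2}$ for $|\xi'|\leq1$;
\item $b\in C^{\infty}_{c}(U_{1/2})$, and $b=1$ on $U_{3/8}$.
\end{itemize}
Define a self-adjoint operator on $L^{2}(\Rn)$ by
\[
\wt H:=\kappa(hD_{1})+\kappa_{0}(hD')+b(hD)\big(H^{\sharp}-|hD|^{2}+1\big)b(hD).
\]
The last term is a finite sum $\sum_{l}b_{l}(hD)c^{l}(x)b_{l}^{\circ}(hD)$, where the $c^{l}$ are the entries of $c^{\sharp}-(\mathrm{Id},1)$ and $b_{l},b_{l}^{\circ}\in C^{\infty}_{c}(U_{1/2})$ are real. Let $\wt H_{y}=\wt p(y,hD)$ be the Fourier multiplier obtained by replacing each $c^{l}$ by the constant $c^{l}(y)$. Then $\wt p=p^{\sharp}$ on $\Rn\times U_{3/8}$. As $\varepsilon_{0}$ is small,
\begin{equation}\label{eq:forward}
\tfrac{i}{h}[\wt H,x_{1}]\geq\tfrac14,\qquad\partial_{\xi_{1}}\wt p\geq\tfrac14.
\end{equation}
Write $Q_{I}:=\mathbf{1}_{I}(\wt H)$ and $Q:=Q_{(-\infty,0]}$.

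\begin{lemma}\label{lem:prop}
Let $y\in\Rn$, and set $X:=(x_{1}-y_{1})/h$ and $w_{y}:=1+|x-y|^{2}/\ell^{2}$. Then
\begin{equation}\label{eq:decay}
\|\lb X\rb^{-N}e^{-it\wt H}\lb X\rb^{-N}\|\lesssim\lb t\rb^{-N}\quad(t\geq0),
\end{equation}
and the same holds for $\wt H_{y}$. For all $E\in\R$ and all intervals $I\subseteq[E-\sigma,E+\sigma]$,
\begin{equation}\label{eq:smoothing}
\big\|w_{y}^{-1}\big(i+\sigma^{-1}(\wt H_{y}-E)\big)Q_{I}\big\|^{2}\lesssim|I|/\sigma.
\end{equation}
\end{lemma}
\begin{proof}
Let $w(s):=\lb(s-s_{0})/R\rb^{-q}$ with $q\geq1$, and let $\phi'=w^{2}$. We claim that there is a $K=K(n,q)$ such that
\begin{equation}\label{eq:poscomm}
\tfrac{i}{h}[\wt H,\phi(x_{1})]\geq\tfrac18w(x_{1})^{2}\quad\text{if }R\geq Kh.
\end{equation}
The operator $\wt H-hD_{1}-\kappa_{0}(hD')$ has a kernel in the variable $x_{1}$, with values in the operators on $L^{2}(\R^{n-1})$, whose norm at $(s,s')$ is $O(h^{-1}\lb(s-s')/h\rb^{-N})$. Moreover,
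\[
\phi(s')-\phi(s)=w(s)w(s')(s'-s)\Big(1+O\big(\tfrac{|s-s'|}{R}\lb\tfrac{s-s'}{R}\rb^{2q}\big)\Big).
\]
By Schur's test, $\frac{i}{h}[\wt H,\phi]=w\big(\frac{i}{h}[\wt H,x_{1}]+O(h/R)\big)w$. So \eqref{eq:poscomm} follows from \eqref{eq:forward}.

For \eqref{eq:decay}, let $T\geq1$ and set
\[
\Phi_{t}:=\int_{X+T/16-t/8}^{\infty}\lb s/K\rb^{-2N-1}\ud s.
\]
By \eqref{eq:poscomm}, $\partial_{t}\Phi_{t}+i[\wt H,\Phi_{t}]\leq0$. Hence $\lb\Phi_{t}u(t),u(t)\rb$ is nonincreasing for $u(t)=e^{-it\wt H}u(0)$. Since $\Phi_{0}\lesssim T^{-2N}\lb X\rb^{2N}$ and $\lb X\rb^{-2N}\lesssim\Phi_{T}+T^{-2N}$, we obtain \eqref{eq:decay} at time $T$. The argument applies equally to $\wt H_{y}$.

Next, take $q=1$, $R=\ell$ and $s_{0}=y_{1}$, with $\|\phi\|_{\infty}\lesssim\ell$. If $u=Q_{I}u$ and $E'\in I$, then $\|(\wt H-E')u\|\leq|I|\|u\|$. Thus \eqref{eq:poscomm} gives $\|wu\|^{2}\lesssim h^{-1}\ell|I|\|u\|^{2}$, and so
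\[
\|w_{y}^{-1/2}Q_{I}\|^{2}\lesssim|I|/\sigma.
\]
We have $|c^{l}(x)-c^{l}(y)|\lesssim\sigma w_{y}^{1/2}$, and $b_{l}(hD)$ and $b_{l}^{\circ}(hD)$ are uniformly bounded on $L^{2}$ weighted by any fixed power of $w_{y}$. Therefore $\|w_{y}^{-1}(\wt H-\wt H_{y})w_{y}^{1/2}\|\lesssim\sigma$. Now \eqref{eq:smoothing} follows upon writing $\wt H_{y}-E=(\wt H-E)-(\wt H-\wt H_{y})$.
\end{proof}

For an operator $Y$ from $L^{2}(\Rn)$ to a Hilbert space, set
\[
\|Y\|_{*}^{2}:=\sup_{I}\frac{h^{n}\|YQ_{I}\|_{\HS}^{2}}{\min(|I|,1)},
\]
where $I$ ranges over all intervals of positive length. Note that $\|ZY\|_{*}\leq\|Z\|\|Y\|_{*}$. For a symbol $e$ supported in $\Rn\times U_{1/2}$, set
\[
\|e\|_{\Sigma}^{2}:=\sup_{E\in\R}\int_{\Rn}\int_{\{\wt p(x,\cdot)=E\}}|e(x,\xi)|^{2}\ud S(\xi)\ud x,\qquad[e]:=\max_{|\gamma|\leq2}\sigma^{|\gamma|}\|\partial_{\xi}^{\gamma}e\|_{\infty}.
\]
The next lemma requires no regularity in $x$.

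\begin{lemma}\label{lem:star}
Let $e$ be supported in $\Rn\times U_{1/2}$. Then
\[
\|\Op(e)\|_{*}\lesssim\sum_{|\gamma|\leq2}\sigma^{|\gamma|}\|\partial_{\xi}^{\gamma}e\|_{\Sigma}.
\]
In particular, $\|\Op(e)\|_{*}\lesssim[e]$ if $e$ is supported in $B_{2}\times U_{1/2}$.
\end{lemma}
\begin{proof}
By \eqref{eq:forward}, the level sets of $\wt p(x,\cdot)$ are uniformly Lipschitz graphs. The coarea formula gives $\|\Op(e)\|_{\HS}^{2}\lesssim h^{-n}\|e\|_{\Sigma}^{2}$, which covers $|I|\geq1$. Since $\|\Op(e)Q_{I}\|_{\HS}^{2}$ is additive in $I$, it remains to consider $I\subseteq[E-\sigma,E+\sigma]$.

We have $\Op(e)u(y)=\lb u,f_{y}\rb$ with $\wh{f_{y}}(k)=e^{-iy\cdot k}\overline{e(y,hk)}$, so that $\|\Op(e)Q_{I}\|_{\HS}^{2}=\int\|Q_{I}f_{y}\|^{2}\ud y$. The adjoint of \eqref{eq:smoothing} and Plancherel's theorem yield
\begin{align*}
\|Q_{I}f_{y}\|^{2}&\lesssim\frac{|I|}{\sigma}\big\|w_{y}\big(-i+\sigma^{-1}(\wt H_{y}-E)\big)^{-1}f_{y}\big\|^{2}\\
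&\lesssim\frac{|I|}{\sigma h^{n}}\sum_{|\gamma|\leq2}\int|\sigma^{|\gamma|}\partial_{\xi}^{\gamma}e(y,\xi)|^{2}\Big\lb\frac{\wt p(y,\xi)-E}{\sigma}\Big\rb^{-2}\ud\xi.
\end{align*}
Integrate in $y$ and apply the coarea formula.
\end{proof}

\begin{proposition}\label{prop:onewayweyl}
Let $\psi\in C^{\infty}_{c}(U_{1/8})$ be real. Then
\[
\|\chi\psi(hD)Q\|_{\HS}^{2}=(2\pi h)^{-n}\iint_{p\leq0}\chi(x)^{2}\psi(\xi)^{2}\ud x\ud\xi+O(h^{1-n}).
\]
\end{proposition}
\begin{proof}
Let $f_{y}:=\psi(hD)\delta_{y}$. The left side equals $\int\chi(y)^{2}\|Qf_{y}\|^{2}\ud y$. By \eqref{eq:decay} the spectral measure of $f_{y}$ has no atoms, and
\[
\|Qf_{y}\|^{2}=\frac12\|f_{y}\|^{2}+\frac1\pi\int_{0}^{\infty}\mathrm{Im}\lb e^{-it\wt H}f_{y},f_{y}\rb\frac{\ud t}{t}.
\]
The same formula holds for $\wt H_{y}$. In that case the left side is $(2\pi h)^{-n}\Psi(c^{\sharp}(y))$, where $\Psi(G,\rho):=\int_{G\xi\cdot\xi\leq\rho}\psi^{2}\ud\xi$ is smooth near $(\mathrm{Id},1)$. By \eqref{eq:LP} and \eqref{eq:pairing},
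\[
\int\chi^{2}\big(\Psi(c)-\Psi(c^{\sharp})\big)=\int\chi^{2}\nabla\Psi(c^{\sharp})\cdot(c-c^{\sharp})+O(\mu_{2}^{-2\alpha})=O(h).
\]
So it suffices to show that $\int_{0}^{\infty}|Z(t)|t^{-1}\ud t\lesssim h$, where
\[
Z(t):=h^{n}\int\chi(y)^{2}\big\lb(e^{-it\wt H}-e^{-it\wt H_{y}})f_{y},f_{y}\big\rb\ud y.
\]

Set $V_{y}:=\wt H-\wt H_{y}$ and $f_{y}(s):=e^{-is\wt H_{y}}f_{y}$. By Duhamel's formula, applied twice, the inner product in $Z(t)$ equals
\[
-i\int_{0}^{t}\lb V_{y}f_{y}(s),f_{y}(s-t)\rb\ud s-\int_{0}^{t}\!\int_{0}^{s}\big\lb e^{-i(s-s')\wt H}V_{y}f_{y}(s'),V_{y}f_{y}(s-t)\big\rb\ud s'\ud s.
\]
Since $|c^{l}(x)-c^{l}(y)|\lesssim h^{\alpha}\lb(x-y)/h\rb$, Plancherel's theorem gives $\|V_{y}f_{y}(s)\|\lesssim h^{\alpha-n/2}\lb s\rb$. Hence the second term is $O(h^{2\alpha-n}t^{2}\lb t\rb^{2})$. After substituting $x=y+hz$, the first term becomes
\[
h^{-n}\sum_{l}\int K_{l}(t,z,c^{\sharp}(y))\big(c^{l}(y+hz)-c^{l}(y)\big)\ud z,
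\]
where the Fourier transform of $K_{l}$ in $z$, at the point $\zeta$, is
\[
\frac{-i}{(2\pi)^{n}}\int_{0}^{t}\!\int e^{-isp^{\sharp}(y,\xi+\zeta)-i(t-s)p^{\sharp}(y,\xi)}(b_{l}^{\circ}\psi)(\xi+\zeta)(b_{l}\psi)(\xi)\ud\xi\ud s.
\]
This has compact support in $\zeta$, and the $\xi_{1}$ derivative of the phase has modulus at least $t/4$. Integration by parts shows that $K_{l}$ and its gradient in the last argument are $O(t\lb t\rb^{-N}\lb z\rb^{-N})$. So the $C^{\alpha}$ norm of $y\mapsto\chi(y)^{2}K_{l}(t,z,c^{\sharp}(y))$ obeys the same bound. Write $c^{l}(y+hz)-c^{l}(y)=\int_{0}^{1}hz\cdot\nabla c^{l}(y+shz)\ud s$ and apply \eqref{eq:pairing}. We obtain
\[
|Z(t)|\lesssim ht\lb t\rb^{-N}+h^{2\alpha}t^{2}\lb t\rb^{2}.
\]
Use this for $t\leq h^{-1/10}$. For larger $t$ use the bound $|Z(t)|\lesssim\lb t\rb^{-N}$ from \eqref{eq:decay}.
\end{proof}

\section{The elliptic case}\label{sec:elliptic}

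Away from the unit sphere in frequency, the only property of $\alpha$ that matters is that $2\alpha\geq1$.

\begin{proposition}\label{prop:elliptic}
Let $\psi_{-}$ and $1-\psi_{+}$ be real elements of $C^{\infty}_{c}(\Rn)$. Suppose that $\psi_{-}$ is supported in $\{|\xi|\leq19/20\}$ and $\psi_{+}$ in $\{|\xi|\geq21/20\}$. Then
\begin{align}
\|(1-P)\chi\psi_{-}(hD)\|_{\HS}^{2}&\lesssim h^{2\alpha-n},\label{eq:low}\\
\|P\chi\psi_{+}(hD)\|_{\HS}^{2}&\lesssim h^{2\alpha}\sum_{E_{j}\leq0}\|u_{j}\|_{H^{1}_{h}(B_{2})}^{2}.\label{eq:high}
\end{align}
\end{proposition}
\begin{proof}
Let $f_{y}:=\psi_{-}(hD)\delta_{y}$, so that the left side of \eqref{eq:low} is $\int\|(1-P)\chi f_{y}\|^{2}\ud y$. On $\supp(\psi_{-})$ the values of $p(y,\cdot)$ lie in $[-2,-1/20]$. For $z$ on the circle with diameter $[-3,-1/40]$, set $v_{z}:=(z-p(y,hD))^{-1}f_{y}$. Then $f_{y}=\frac{1}{2\pi i}\oint v_{z}\ud z$ and $|v_{z}|+|h\nabla v_{z}|\lesssim h^{-n}\lb(x-y)/h\rb^{-N}$. By \eqref{eq:hyp},
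\[
(z-H)\chi v_{z}=\chi f_{y}+\sum_{|\beta|\leq1}(hD)^{\beta}g_{z,\beta},
\]
where $g_{z,\beta}$ is supported in $B_{1}$ and $\|g_{z,\beta}\|\lesssim h^{\alpha-n/2}\lb y\rb^{-n}$. Apply $(z-H)^{-1}(1-P)$, which is holomorphic for $\mathrm{Re}\,z<0$, and integrate over the circle. The term with $\chi f_{y}$ vanishes. The others are bounded using \eqref{eq:energy} and duality. Thus $\|(1-P)\chi f_{y}\|\lesssim h^{\alpha-n/2}\lb y\rb^{-n}$, which proves \eqref{eq:low}.

For \eqref{eq:high}, let $E_{j}\leq0$ and $v:=\psi_{+}(hD)\chi u_{j}$, and regard $H$ as a differential operator on $\Rn$. Then
\[
(H-E_{j})v=[H,\psi_{+}(hD)]\chi u_{j}+\psi_{+}(hD)[H,\chi]u_{j}.
\]
Schur's test and \eqref{eq:hyp} give $\|[c,\psi_{+}(hD)]\|\lesssim h^{\alpha}$. So the right side has $H^{-1}_{h}$ norm $O(h^{\alpha}\|u_{j}\|_{H^{1}_{h}(B_{2})})$. By the support of $\psi_{+}$, we have $\lb(H-E_{j})v,v\rb\gtrsim\|v\|_{H^{1}_{h}}^{2}$. Hence $\|v\|\lesssim h^{\alpha}\|u_{j}\|_{H^{1}_{h}(B_{2})}$. Square this and sum over $j$.
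\end{proof}

\section{Averaging over directions}\label{sec:directions}

In this section $\psi\in C^{\infty}_{c}(U_{1/8})$ is real and $a(x,\xi):=\chi(x)\psi(\xi)$.

\subsection{A corrected symbol}
The bracket $\{p_{\mu},a\}$ can be as large as $\mu^{1/10}$. We first show that its average along short line segments is smaller for most directions. For $2\leq\mu\leq\mu_{1}$, set
\[
\tau_{\mu}:=\mu^{-3/4},\qquad v_{\mu}(x,\xi):=\nabla_{\xi}p_{\leq\mu}(x,\xi)=2G_{\leq\mu}(x)\xi.
\]

\begin{lemma}\label{lem:average}
Let $2\leq\mu\leq\mu_{1}$, and let $f\in L^{\infty}(\Rn)$ have Fourier support in $\{\mu/2\leq|k|\leq2\mu\}$. Set
\[
\mathcal{A}f(x,\xi):=\frac{1}{\tau_{\mu}}\int_{0}^{\tau_{\mu}}f(x+tv_{\mu}(x,\xi))\ud t.
\]
Then $\|\mathbf{1}_{B_{1}\times U_{1/4}}\mathcal{A}f\|_{\Sigma}\lesssim\mu^{-1/8}\|f\|_{\infty}$.
\end{lemma}
\begin{proof}
Write $\tau=\tau_{\mu}$ and suppose that $\|f\|_{\infty}=1$. On $B_{1}\times U_{1/4}$ we have $\wt p=p^{\sharp}$, and only levels $E$ with $1+E\in[1/2,2]$ occur. Parametrize such a level set by $\xi=(E+\rho^{\sharp}(x))^{1/2}G^{\sharp}(x)^{-1/2}\vartheta$ with $\vartheta\in S^{n-1}$. Then $v_{\mu}=T(x)\vartheta$, where the matrix $T$ is bounded in $C^{\alpha}$ and has a bounded inverse.

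Cover $B_{1}$ by $O(\tau^{-n})$ cubes of side $\tau$, and consider one of them, with center $y$. Since $\|\nabla f\|_{\infty}\lesssim\mu$, replacing $T(x)$ by $T(y)$ changes $\mathcal{A}f$ on this cube by $O(\mu\tau^{1+\alpha})=O(\mu^{-17/40})$. We may then replace $f$ by $\phi f$, where $\phi$ is a bump function at scale $\tau$ which equals $1$ on a fixed dilate of the cube. By Plancherel's theorem, the integral of the square over the cube and the sphere is at most a multiple of
\[
\int|\wh{\phi f}(k)|^{2}\int_{S^{n-1}}\lb\tau k\cdot T(y)\vartheta\rb^{-2}\ud\vartheta\ud k\lesssim\int|\wh{\phi f}(k)|^{2}\lb\tau k\rb^{-1}\ud k\lesssim(\mu\tau)^{-1}\tau^{n}.
\]
In the last step we used \eqref{eq:tail}. Since $\mu\tau=\mu^{1/4}$, summation over the cubes completes the proof.
\end{proof}

We write $e\in\mu^{s}S_{\mu}$ if $|\partial_{x}^{\beta}\partial_{\xi}^{\gamma}e|\leq C_{\beta,\gamma}\mu^{s+|\beta|+|\gamma|/4}$ on $\Rn\times U_{1/2}$ for all $\beta$ and $\gamma$, with constants independent of $h$ and of the dyadic parameters.

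\begin{proposition}\label{prop:corrector}
For each $m$ there exists a symbol $\wt a=a+\sum_{m<\mu\leq\mu_{1}}e_{\mu}$, with $e_{\mu}\in\mu^{-13/20}S_{\mu}$ supported in $B_{1}\times U_{1/4}$, such that
\begin{equation}\label{eq:bracket}
\|\Op(\{p_{\leq\mu_{1}},\wt a\})\|_{*}\lesssim m^{1/10}.
\end{equation}
Moreover,
\begin{equation}\label{eq:abounds}
\begin{gathered}
[\wt a-a]\lesssim m^{-13/20},\qquad[\wt a]+[\nabla_{\xi}\wt a]\lesssim1,\\
[\nabla_{x}\wt a]\lesssim h^{-7/30},\qquad[\nabla_{x}\nabla_{\xi}\wt a]\lesssim h^{-2/5},\qquad[\nabla_{x}^{2}\wt a]\lesssim h^{-9/10}.
\end{gathered}
\end{equation}
\end{proposition}
\begin{proof}
If $m\geq\mu_{1}$ then $\wt a=a$, and the claims follow from \eqref{eq:LP} and Lemma \ref{lem:star}. So let $m<\mu\leq\mu_{1}$. With $f_{\mu}:=\nabla_{x}p_{\mu}$, set
\begin{align*}
\Gamma_{\mu}(x,\xi)&:=\int_{0}^{\tau_{\mu}}\Big(1-\frac{t}{\tau_{\mu}}\Big)f_{\mu}(x+tv_{\mu},\xi)\ud t,\\
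f_{\mu}^{\mathrm{av}}(x,\xi)&:=\frac{1}{\tau_{\mu}}\int_{0}^{\tau_{\mu}}f_{\mu}(x+tv_{\mu},\xi)\ud t.
\end{align*}
By \eqref{eq:LP} and the chain rule, $f_{\mu}(x+tv_{\mu},\xi)\in\mu^{1/10}S_{\mu}$ uniformly for $0\leq t\leq\tau_{\mu}$. Hence $\Gamma_{\mu}\in\mu^{-13/20}S_{\mu}$. Since $|\nabla_{x}v_{\mu}|\lesssim\mu^{1/10}$, we have
\[
v_{\mu}\cdot\nabla_{x}\big(f_{\mu}(x+tv_{\mu},\xi)\big)=\partial_{t}\big(f_{\mu}(x+tv_{\mu},\xi)\big)+O(t\mu^{6/5}).
\]
An integration by parts in $t$ gives
\begin{equation}\label{eq:homological}
v_{\mu}\cdot\nabla_{x}\Gamma_{\mu}=f_{\mu}^{\mathrm{av}}-f_{\mu}+O(\mu^{-3/10}).
\end{equation}

Starting from $a_{m}:=a$, define
\[
e_{\mu}:=-\Gamma_{\mu}\cdot g_{\mu},\qquad a_{\mu}:=a_{\mu/2}+e_{\mu},\qquad\wt a:=a_{\mu_{1}}.
\]
Here $g_{\mu}$ is the convolution in $\xi$ of $\nabla_{\xi}a_{\mu/2}$ with a standard mollifier of radius $\mu^{-1/4}/50$. These radii sum to less than $1/8$, so all supports stay in $B_{1}\times U_{1/4}$.

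Fix $N$ and set $K_{\mu}:=\max_{|\beta|\leq N}\mu^{-|\beta|}\|\partial_{x}^{\beta}\nabla_{\xi}a_{\mu}\|_{\infty}$. Letting the $\xi$ derivatives of $g_{\mu}$ fall on the mollifier, we find for $|\beta|\leq N$ and all $\gamma$ that
\[
|\partial_{x}^{\beta}\partial_{\xi}^{\gamma}e_{\mu}|\lesssim K_{\mu/2}\,\mu^{-13/20+|\beta|+|\gamma|/4}.
\]
In particular $K_{\mu}\leq(1+C\mu^{-2/5})K_{\mu/2}$. So $K_{\mu}\lesssim1$, and $e_{\mu}\in\mu^{-13/20}S_{\mu}$. Summing these bounds and using $\sigma\mu_{1}^{1/4}\leq1$, we obtain \eqref{eq:abounds}. In the same way,
\[
|\nabla_{\xi}a_{\mu}|+|\nabla_{\xi}^{2}a_{\mu}|\lesssim1,\qquad|\nabla_{x}a_{\mu}|\lesssim\mu^{7/20},\qquad|\nabla_{x}\nabla_{\xi}a_{\mu}|\lesssim\mu^{3/5}.
\]

By \eqref{eq:homological},
\begin{align*}
\{p_{\leq\mu},a_{\mu}\}-\{p_{\leq\mu/2},a_{\mu/2}\}&=\{p_{\mu},a_{\mu/2}\}+\{p_{\leq\mu},e_{\mu}\}\\
&=-f_{\mu}^{\mathrm{av}}\cdot g_{\mu}+f_{\mu}\cdot(g_{\mu}-\nabla_{\xi}a_{\mu/2})-\Gamma_{\mu}\cdot(v_{\mu}\cdot\nabla_{x})g_{\mu}\\
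&\quad+\nabla_{\xi}p_{\mu}\cdot\nabla_{x}a_{\mu/2}-\nabla_{x}p_{\leq\mu}\cdot\nabla_{\xi}e_{\mu}+O(\mu^{-3/10}).
\end{align*}
The second through fifth terms are $O(\mu^{-3/20})$, $O(\mu^{-1/20})$, $O(\mu^{-11/20})$ and $O(\mu^{-3/10})$. Lemma \ref{lem:average}, applied to the entries of $\nabla c_{\mu}$, gives
\[
\|f_{\mu}^{\mathrm{av}}\cdot g_{\mu}\|_{\Sigma}\lesssim\mu^{1/10-1/8}=\mu^{-1/40}.
\]
As $\{p_{\leq m},a\}=O(m^{1/10})$, summation over $\mu$ yields $\|\{p_{\leq\mu_{1}},\wt a\}\|_{\Sigma}\lesssim m^{1/10}$. For $|\gamma|\in\{1,2\}$ the symbol bounds give
\[
\sigma^{|\gamma|}|\partial_{\xi}^{\gamma}\{p_{\leq\mu_{1}},\wt a\}|\lesssim\sigma^{|\gamma|}\mu_{1}^{7/20+|\gamma|/4}\lesssim h^{9/19-2/5}\leq1.
\]
Now Lemma \ref{lem:star} implies \eqref{eq:bracket}.
\end{proof}

In the next lemma we compare the displacement $h\mu$ caused by a coefficient of frequency $\mu$ with the scale $\nu^{-1/4}$ on which $e_{\nu}$ resolves directions.

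\begin{lemma}\label{lem:commutator}
For $\wt a$ as in Proposition \ref{prop:corrector},
\[
\big\|\tfrac{i}{h}[H^{\sharp},\Op(\wt a)]-\Op(\{p^{\sharp},\wt a\})\big\|_{*}\lesssim1.
\]
\end{lemma}
\begin{proof}
We have $H^{\sharp}=\Op(q)$, where $q=p^{\sharp}+h\sum_{i,j}(D_{i}G^{\sharp}_{ij})\xi_{j}$. By \eqref{eq:LP} and \eqref{eq:abounds},
\[
[\{q-p^{\sharp},\wt a\}]\lesssim h\mu_{2}^{11/10}+h\mu_{2}^{1/10}h^{-7/30}\lesssim1.
\]
By Lemma \ref{lem:star} we may therefore replace $p^{\sharp}$ by $q$. The Leibniz rule gives
\[
H^{\sharp}\Op(\wt a)=\Op(q\wt a-ih\nabla_{\xi}q\cdot\nabla_{x}\wt a+e)
\]
with $[e]\lesssim h^{2}[\nabla_{x}^{2}\wt a]\lesssim h$.

For the other product, note that $q$ is a sum over $\mu\leq\mu_{2}$ and $|\gamma|\leq2$ of terms $d(x)\xi^{\gamma}$, where $\|d\|_{\infty}\lesssim\mu^{-\alpha}$ and $\wh d$ is supported in $\{|k|\leq2\mu\}$. Also, $\wt a$ is a sum of symbols $e_{\nu}\in\nu^{-13/20}S_{\nu}$ with $\nu\leq\mu_{1}$, if we set $e_{1}:=a$. Since $h\mu_{2}^{11/10}\leq1$, it suffices to show that
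\begin{equation}\label{eq:remainder}
\big\|\big(\Op(e_{\nu})d-\Op(e_{\nu}d-ih\nabla_{\xi}e_{\nu}\cdot\nabla d)\big)(hD)^{\gamma}\big\|_{*}\lesssim h^{2}\mu^{11/10}\nu^{-3/20}.
\end{equation}

Suppose first that $h\mu\leq\nu^{-1/4}$. The operator in \eqref{eq:remainder} has symbol $\xi^{\gamma}(K_{x,\xi}*d)(x)$, where
\[
\wh{K_{x,\xi}}(k)=\varphi\big(\tfrac{k}{4\mu}\big)\big(e_{\nu}(x,\xi+hk)-e_{\nu}(x,\xi)-hk\cdot\nabla_{\xi}e_{\nu}(x,\xi)\big).
\]
By Taylor's formula, this is $(h\mu)^{2}\nu^{-3/20}$ times a bump function at scale $\mu$. So $\|K_{x,\xi}\|_{L^{1}}\lesssim(h\mu)^{2}\nu^{-3/20}$, and each $\xi$ derivative costs a factor $\nu^{1/4}\leq\sigma^{-1}$. The symbol is supported in $B_{1}\times U_{3/8}$, and Lemma \ref{lem:star} gives \eqref{eq:remainder}.

If $h\mu>\nu^{-1/4}$, we estimate the three terms separately. By Lemma \ref{lem:star}, the last two contribute $O(\mu^{-\alpha}\nu^{-13/20})$ and $O(h\mu^{1-\alpha}\nu^{-2/5})$. Both are at most a multiple of the right side of \eqref{eq:remainder}. By the frequency supports, the first term equals
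\[
\big(\Op(e_{\nu})\lb x\rb^{2n}\big)\,d\,\Op\big(\lb x\rb^{-2n}\xi^{\gamma}b(\xi)\big).
\]
The left factor has a symbol in $\nu^{-13/20}S_{\nu}$ with the same support as $e_{\nu}$. As $h\nu^{5/4}\leq1$, its norm is $O(\nu^{-13/20})$, by rescaling and the Calder\'on--Vaillancourt theorem \cite{CV}. The right factor has bounded $*$-norm by Lemma \ref{lem:star}. So this term is also $O(\mu^{-\alpha}\nu^{-13/20})$.
\end{proof}

\subsection{Interaction of thin energy shells}
Frequencies above $\mu_{1}$ need no correction. For these, the spectral projections themselves provide the averaging.

\begin{lemma}\label{lem:shells}
Let $f\in L^{\infty}(\Rn)$ and $\delta>0$ satisfy one of the following conditions:
\begin{enumerate}
\item $\supp\wh f\subseteq\{\mu/2\leq|k|\leq2\mu\}$ with $\mu_{1}\leq\mu\leq\mu_{3}$, and $\delta=(\mu\ell)^{-1/2}$;
\item $\supp\wh f\subseteq\{|k|\geq\mu_{3}\}$, and $\delta=\sigma^{1/4}$.
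\end{enumerate}
Let $e\in C^{\infty}_{c}(B_{1}\times U_{1/4})$ and $|\beta|\leq1$, and let $I\subseteq[-\sigma,\sigma]$ be an interval. Then
\[
\|P_{I}(hD)^{\beta}f\Op(e)Q_{I}\|_{\HS}\lesssim(h^{-n}|I|)^{1/2}\|f\|_{\infty}\big(\delta[e]+\ell[\nabla_{x}e]\big).
\]
\end{lemma}
\begin{proof}
Suppose that $\|f\|_{\infty}=1$. Choose $O(\ell^{-n})$ bump functions $\phi_{j}$ at scale $\ell$, with centers $y_{j}$, which sum to $1$ on $B_{1}$. Choose real bump functions $\wt\phi_{j}$ at scale $\ell$, with boundedly overlapping supports in $B_{2}$, such that $\wt\phi_{j}=1$ near $\supp(\phi_{j})$. By Lemma \ref{lem:star} and \eqref{eq:dual}, replacing $e$ by $\sum_{j}\phi_{j}(x)e(y_{j},\xi)$ produces the term $\ell[\nabla_{x}e]$. It remains to estimate $P_{I}(hD)^{\beta}\sum_{j}Y_{j}$, where $Y_{j}:=\phi_{j}f\,e(y_{j},hD)Q_{I}$.

Write $q_{j}:=p^{\sharp}(y_{j},\cdot)$. For $u=P_{I}u$ we have
\[
q_{j}(hD)\wt\phi_{j}u=\wt\phi_{j}Hu+[H,\wt\phi_{j}]u+(q_{j}(hD)-H)\wt\phi_{j}u.
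\]
Here $\|Hu\|\leq\sigma\|u\|$, $|h\nabla\wt\phi_{j}|\lesssim\sigma$, and $|c-c^{\sharp}(y_{j})|\lesssim\sigma$ on $\supp(\wt\phi_{j})$. So \eqref{eq:energy} gives
\[
\sum_{j}\big\|(i+\sigma^{-1}q_{j}(hD))\wt\phi_{j}u\big\|_{H^{-1}_{h}}^{2}\lesssim\|u\|^{2}.
\]
Set $\Theta_{j}:=\lb q_{j}/\sigma\rb^{-1}+\sigma$, so that $\lb\xi\rb^{2}\lb q_{j}(\xi)/\sigma\rb^{-1}\lesssim\Theta_{j}(\xi)$. By duality,
\begin{equation}\label{eq:left}
\Big\|P_{I}(hD)^{\beta}\sum_{j}Y_{j}\Big\|_{\HS}^{2}\lesssim\sum_{j}\|\Theta_{j}(hD)Y_{j}\|_{\HS}^{2}.
\end{equation}

Next, let $n_{j}:=e(y_{j},\cdot)(i+q_{j}/\sigma)^{-1}$. By \eqref{eq:smoothing} with $E=0$,
\[
\|\Theta_{j}(hD)Y_{j}\|_{\HS}^{2}\lesssim\sigma^{-1}|I|\,\|\Theta_{j}(hD)\phi_{j}f\,n_{j}(hD)w_{y_{j}}\|_{\HS}^{2}.
\]
Commute the polynomial $w_{y_{j}}$ through $n_{j}(hD)$. This expresses $\phi_{j}n_{j}(hD)w_{y_{j}}$ as a sum of $O(1)$ terms $\phi\,g(hD)$, where $\phi$ is a bump function at scale $\ell$ and $|g|\lesssim[e]\lb q_{j}/\sigma\rb^{-1}\mathbf{1}_{U_{1/4}}$. For each of them, Plancherel's theorem gives
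\begin{equation}\label{eq:right}
\|\Theta_{j}(hD)\phi f\,g(hD)\|_{\HS}^{2}\lesssim[e]^{2}h^{-n}\int|\wh{\phi f}(k)|^{2}\Lambda(hk)\ud k,
\end{equation}
where
\[
\Lambda(\zeta):=\int_{U_{1/4}}\Theta_{j}(\xi+\zeta)^{2}\lb q_{j}(\xi)/\sigma\rb^{-2}\ud\xi\lesssim\sigma.
\]
We claim that
\begin{equation}\label{eq:overlap}
\Lambda(\zeta)\lesssim\sigma^{2}/|\zeta|\quad(|\zeta|\leq1/4),\qquad\Lambda(\zeta)\lesssim\sigma^{3/2}\quad(|\zeta|\geq1/4).
\end{equation}

The summand $\sigma$ in $\Theta_{j}$ contributes $O(\sigma^{3})$. For the other summand, make a linear change of variables close to the identity, so that $q_{j}$ becomes a multiple of $|\xi|^{2}-1$. On the sphere $|\xi|=R$ we have
\[
|\xi+\zeta|^{2}-1=2R|\zeta|(t-t_{0}),\qquad t=\frac{\xi\cdot\zeta}{R|\zeta|},\qquad t_{0}=\frac{1-R^{2}-|\zeta|^{2}}{2R|\zeta|}.
\]
Under surface measure, $t$ has density $O((1-t^{2})^{-1/2})$. If $|\zeta|\gtrsim1$, the integral of $\lb(|\xi+\zeta|^{2}-1)/\sigma\rb^{-2}$ over the sphere is therefore $O(\sigma^{1/2})$. If $|\zeta|\leq1/2$ and $|R^{2}-1|\leq|\zeta|/10$, then $|t_{0}|\leq1/3$ and this integral is $O(\sigma/|\zeta|)$. In both cases the radial integration gives a further factor $\sigma$. The radii with $|R^{2}-1|>|\zeta|/10$ contribute $O(\sigma^{2}/|\zeta|)$, by the decay of $\lb q_{j}/\sigma\rb^{-2}$ alone. This proves \eqref{eq:overlap}.

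By \eqref{eq:overlap}, $\Lambda(hk)\lesssim\sigma\delta^{2}$ when $k$ is within distance $\mu/4$ of $\supp\wh f$, where we take $\mu=\mu_{3}$ in case (2). For the remaining $k$ we use \eqref{eq:tail} and $(\mu\ell)^{-2}\lesssim\delta^{2}$. So \eqref{eq:right} is $O([e]^{2}h^{-n}\sigma\delta^{2}\ell^{n})$. Insert this in \eqref{eq:left} and sum over $j$.
\end{proof}

\section{The characteristic case}\label{sec:char}

We can now treat the frequencies near the unit sphere.

\begin{theorem}\label{thm:micro}
In the setting of Section \ref{subsec:coef}, let $\omega\in S^{n-1}$ and let $\psi\in C^{\infty}_{c}(U_{1/8})$ be real. Then
\[
\|P\chi\psi(hD)\|_{\HS}^{2}=(2\pi h)^{-n}\iint_{p\leq0}\chi(x)^{2}\psi(\xi)^{2}\ud x\ud\xi+O(h^{1-n}).
\]
\end{theorem}
\begin{proof}
Let $A:=\chi\psi(hD)=\Op(a)$. Identity \eqref{eq:index} follows by subtracting $\|PAQ\|_{\HS}^{2}$ from each term on its left side. By Proposition \ref{prop:onewayweyl}, it thus suffices to show that
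\begin{equation}\label{eq:goal}
\|PA(1-Q)\|_{\HS}^{2}+\|(1-P)AQ\|_{\HS}^{2}=\sum_{j}\|Q_{\Omega_{j}}A^{*}u_{j}\|^{2}\lesssim h^{1-n}.
\end{equation}
Here $\Omega_{j}:=(0,\infty)$ if $E_{j}\leq0$, and $\Omega_{j}:=(-\infty,0]$ otherwise.

\subsubsection*{Decomposition in energy}
If $E\in\Omega_{j}$, then both $|E|$ and $|E_{j}|$ are at most $|E-E_{j}|$. So the energies with $|E-E_{j}|<h$ contribute at most $\|AQ_{[-h,h]}\|_{\HS}^{2}\lesssim h^{1-n}$ to \eqref{eq:goal}, by Lemma \ref{lem:star}. For dyadic $m$, set
\[
\Omega_{j,m}:=\{E\in\Omega_{j}\mid hm\leq|E-E_{j}|<2hm\},\qquad I:=[-2hm,2hm].
\]
Let $\wt a$ be the symbol which Proposition \ref{prop:corrector} associates with $m$. Set $\wt A:=\Op(\wt a)$ and $F:=h^{-1}(H\wt A-\wt A\wt H)$, an operator with values in $H^{-1}(M)$. Then $hF^{*}u_{j}=(E_{j}-\wt H)\wt A^{*}u_{j}$, and therefore
\begin{equation}\label{eq:split}
\sum_{j}\|Q_{\Omega_{j,m}}A^{*}u_{j}\|^{2}\leq2\|(A-\wt A)Q_{I}\|_{\HS}^{2}+2m^{-2}\|P_{I}FQ_{I}\|_{\HS}^{2}.
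\end{equation}
The first term on the right is $O(h^{1-n}m^{-3/10})$, by \eqref{eq:abounds} and Lemma \ref{lem:star}. Write
\[
\|Y\|_{I}:=(h^{-n}|I|)^{-1/2}\|P_{I}YQ_{I}\|_{\HS}.
\]
We will show that
\begin{equation}\label{eq:force}
\|F\|_{I}\lesssim m^{7/20}.
\end{equation}
Then the second term in \eqref{eq:split} is also $O(h^{1-n}m^{-3/10})$, and \eqref{eq:goal} follows by summing over $m$.

\subsubsection*{Symbol smoothing}
The operator $H^{\sharp}$ shifts the variable $\xi=hk$ by at most $2h\mu_{2}<1/8$, and $\wt a$ is supported in $B_{1}\times U_{1/4}$. Hence $\wt A\wt H=\wt AH^{\sharp}$. By Lemma \ref{lem:commutator},
\[
iF=\Op(\{p_{\leq\mu_{1}},\wt a\})+\sum_{\mu_{1}<\mu\leq\mu_{2}}\Op(\nabla_{\xi}p_{\mu}\cdot\nabla_{x}\wt a)+F_{0}-F_{1}+iF_{2},
\]
where $\|F_{0}\|_{*}\lesssim1$ and
\[
F_{1}:=\sum_{\mu_{1}<\mu\leq\mu_{2}}\Op(\nabla_{x}p_{\mu}\cdot\nabla_{\xi}\wt a),\qquad F_{2}:=h^{-1}(H-H^{\sharp})\wt A.
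\]
The first term has $*$-norm $O(m^{1/10})$, by \eqref{eq:bracket}. The second has $*$-norm $O(\mu_{1}^{-\alpha}h^{-7/30})=O(1)$. Since $\|\cdot\|_{I}\leq\|\cdot\|_{*}$, only $F_{1}$ and $F_{2}$ remain.

Both are sums of operators $(hD)^{\beta}f\Op(e)$ as in Lemma \ref{lem:shells}. For $F_{1}$, the function $f$ is an entry of $\nabla c_{\mu}$ with $\mu_{1}<\mu\leq\mu_{2}$, and $e$ is a monomial in $\xi$ times an entry of $\nabla_{\xi}\wt a$. Thus
\[
[e]\lesssim1,\qquad[\nabla_{x}e]\lesssim h^{-2/5}.
\]
For $F_{2}$, up to sign $f$ is an entry of $h^{-1}c_{\mu}$ with $\mu_{2}<\mu\leq\mu_{3}$, or of $h^{-1}(c-c_{\leq\mu_{3}})$. The symbol $e$ is either $\wt a$ or $(\xi_{j}+hD_{x_{j}})\wt a$. Thus
\[
[e]\lesssim1,\qquad[\nabla_{x}e]\lesssim h^{-7/30}.
\]

\subsubsection*{Wide energy windows}
Suppose that $2hm>\sigma$, so that $m\gtrsim h^{-10/19}$. We have $(1+|I|)\min(|I|,1)\leq2|I|$. Hence \eqref{eq:dual} and Lemma \ref{lem:star} give $\|(hD)^{\beta}f\Op(e)\|_{I}\lesssim\|f\|_{\infty}[e]$, and
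\[
\|F_{1}\|_{I}+\|F_{2}\|_{I}\lesssim\mu_{2}^{1/10}+h^{-1}\mu_{2}^{-9/10}\lesssim h^{-2/11}\leq h^{-7/38}\lesssim m^{7/20}.
\]

\subsubsection*{Thin energy windows}
If $2hm\leq\sigma$, then Lemma \ref{lem:shells} and \eqref{eq:LP} yield
\[
\|F_{1}\|_{I}\lesssim\sum_{\mu_{1}<\mu\leq\mu_{2}}\mu^{1/10}\big((\mu\ell)^{-1/2}+\ell h^{-2/5}\big)\lesssim h^{\frac{4}{15}-\frac{5}{19}}+h^{\frac{10}{19}-\frac25-\frac1{11}}
\]
and
\begin{align*}
\|F_{2}\|_{I}&\lesssim\sum_{\mu_{2}<\mu\leq\mu_{3}}h^{-1}\mu^{-9/10}\big((\mu\ell)^{-1/2}+\ell h^{-7/30}\big)+h^{-1/10}\big(\sigma^{1/4}+\ell h^{-7/30}\big)\\
&\lesssim h^{\frac{14}{11}-\frac{24}{19}}+h^{\frac{10}{19}-\frac{2}{11}-\frac{7}{30}}+h^{\frac{9}{76}-\frac1{10}}.
\end{align*}
All five exponents are positive. This proves \eqref{eq:force}, and with it the theorem.
\end{proof}

The global result follows by a rescaling which depends on $\lambda$. The term $h$ in \eqref{eq:hyp} is what allows us to include $r<9/10$.

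\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $r\leq9/10$, so that $\theta=r/\alpha$. By the min-max principle, $\cN(\lambda)$ is the rank of
\[
P:=\mathbf{1}_{(-\infty,0]}\big(-\lambda^{-2}\mathrm{div}(G\nabla)-\rho\big)
\]
on $L^{2}(M,\ud x)$. Comparison with a smooth operator gives $\cN(\lambda)\lesssim\lambda^{n}$.

Take a finite atlas in which $\ud x$ is Lebesgue measure; to obtain such a chart, replace one coordinate by an antiderivative of the density. For a small constant $\delta_{0}>0$ and large $\lambda$, set
\[
R:=\delta_{0}\lambda^{\theta-1},\qquad h:=(\lambda R)^{-1}=\delta_{0}^{-1}\lambda^{-\theta}.
\]
Near a point $x_{0}$, introduce coordinates $z\in B_{2}$ by $x=x_{0}+R(G(x_{0})/\rho(x_{0}))^{1/2}z$. Divide the operator by $\rho(x_{0})$, and multiply the density by a constant so that it equals $\ud z$. Neither step changes $P$. The new coefficients satisfy $c(0)=(\mathrm{Id},1)$ and
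\[
|c(z)-c(z')|\leq CR^{r}|z-z'|^{r}\leq CR^{r}h^{r-\alpha}(|z-z'|+h)^{\alpha}=C\delta_{0}^{\alpha}(|z-z'|+h)^{\alpha}.
\]
Extend them to $\Rn$ by composing with the nearest point projection onto $\overline{B_{2}}$. If $\delta_{0}$ is small, then \eqref{eq:hyp} holds, and $C_{0}=\max\rho/\min\rho$ is independent of $x_{0}$ and $\lambda$.

Choose $O(R^{-n})$ such charts with bounded overlap, and real functions $\chi_{i}$ with $\sum_{i}\chi_{i}^{2}=1$, such that $\chi_{i}$ is supported in the ball $B_{1}$ of the $i$-th chart and has uniformly bounded derivatives in $z$. Also fix a partition
\[
\psi_{-}^{2}+\psi_{+}^{2}+\sum_{\omega}\psi_{\omega}^{2}=1
\]
on $\Rn$, with $\psi_{\pm}$ as in Proposition \ref{prop:elliptic} and finitely many $\psi_{\omega}$ as in Theorem \ref{thm:micro}. Then
\[
\cN(\lambda)=\sum_{i}\|P\chi_{i}\|_{\HS}^{2}=\sum_{i}\sum_{\psi}\|P\chi_{i}\psi(hD)\|_{\HS}^{2}.
\]
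By \eqref{eq:high}, bounded overlap and the global energy estimate, the terms with $\psi=\psi_{+}$ sum to $O(h^{2\alpha}\cN(\lambda))=O(h\lambda^{n})$. Note that $p>0$ on $\Rn\times\supp(\psi_{+})$, and $p<0$ on $\Rn\times\supp(\psi_{-})$. By \eqref{eq:low} and Theorem \ref{thm:micro}, the other terms therefore sum to
\[
\sum_{i}\Big((2\pi h)^{-n}\iint_{p\leq0}\chi_{i}^{2}\,\ud z\ud\xi+O(h^{1-n})\Big)=\cW\lambda^{n}+O(R^{-n}h^{1-n}).
\]
Since $R^{-n}h^{1-n}=h\lambda^{n}\lesssim\lambda^{n-\theta}$, the proof is complete.
\end{proof}

\begin{remark}
Trapped waves are allowed by the proof because the only bound we use on the density of states in thin windows, Lemma \ref{lem:star}, concerns $\wt H$. For $H$ itself we only use that $\|Hu\|\leq s\|u\|$ on the range of $P_{[-s,s]}$, together with energy estimates.
\end{remark}

We end by showing that the sharp remainder does not extend to all H\"older classes.

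\begin{proposition}\label{prop:example}
Let $0<2r<\theta\leq1$. There exist positive functions $g,\rho\in C^{r}$ on $\Rn/(2\pi\mathbb{Z})^{n}$ such that \eqref{eq:weyl} fails for $L=-\rho^{-1}\mathrm{div}(g\nabla)$.
\end{proposition}
\begin{proof}
Fix $s>1$ with $2rs<\theta$, and start from $g=\rho=1$. At step $j\geq2$, given smooth positive $g$ and $\rho$, choose a large $\mu$ and set
\[
f:=\cos(\mu x_{1}),\quad\varepsilon:=2^{-j}\mu^{-r},\quad g':=g(1+\varepsilon f),\quad\rho':=\rho\big(1+\tfrac{n+1}{n}\varepsilon f\big).
\]
We mark quantities associated with $(g',\rho')$ by a prime. The constant $\cW$ is a fixed multiple of $\int(\rho/g)^{n/2}$, and
\[
(\rho'/g')^{n/2}=(\rho/g)^{n/2}\Big(1+\tfrac12\varepsilon f-\big(\tfrac12-\tfrac{n-2}{8n}\big)\varepsilon^{2}f^{2}+O(\varepsilon^{3})\Big).
\]
Hence $\cW'\leq(1-\varepsilon^{2}/8)\cW$ for large $\mu$.

Let $\lambda:=\mu^{1/s}$, and let $V$ be the span of the eigenfunctions of $L$ with eigenvalue at most $(\lambda-1)^{2}$. By the smooth Weyl law, $\dim V\geq\cW\lambda^{n}-C\lambda^{n-1}$, with $C$ independent of $\mu$. As $\varepsilon^{2}=4^{-j}\lambda^{-2rs}$, for large $\mu$ we have
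\begin{equation}\label{eq:excess}
\dim V>\cW'\lambda^{n}+j\lambda^{n-\theta}.
\end{equation}
For $u\in V$, elliptic regularity and integration by parts show that $\int fg|\nabla u|^{2}$ and $\int f\rho|u|^{2}$ are $O(\mu^{-N}\lambda^{N+2}\|u\|^{2})$. So, again for large $\mu$,
\begin{equation}\label{eq:rayleigh}
\int g'|\nabla u|^{2}<\lambda^{2}\int\rho'|u|^{2}\quad(u\in V\setminus\{0\}).
\end{equation}

The strict inequalities \eqref{eq:excess} and \eqref{eq:rayleigh} survive all sufficiently small uniform perturbations of $g'$ and $\rho'$. Since $\|\varepsilon f\|_{C^{r}}\lesssim2^{-j}$, the construction converges in $C^{r}$ to positive functions. If the successive values of $\mu$ grow fast enough, then both inequalities hold for the limiting coefficients, for every $j$. By the min-max principle, $\limsup_{\lambda\to\infty}\lambda^{\theta-n}(\cN(\lambda)-\cW\lambda^{n})=\infty$ for the limiting operator.
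\end{proof}

\end{document}
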